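\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\mD}{\mathcal D}
\newcommand{\mI}{\mathcal I}
\newcommand{\mC}{\mathcal C}
\DeclareMathOperator{\E}{\mathbb E}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Symp}{Sp}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Err}{Err}

\title[Mixing for progressions of every length]{Mixing for progressions of every length in $\SL_2(\F_q)$ and related groups}
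\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Tao conjectured that, for fixed $d$ and $k$, the progressions $x,xg,\dots,xg^{k-1}$ are mixing in $\SL_d(\F_q)$ as $q\to\infty$. He proved this for $k=3$, and for $k=4$ and $d=2$ when $g$ is restricted to be diagonalizable over $\F_q$. We prove the conjecture for $\SL_2(\F_q)$, and more generally for every even $d$, for all $k$ and with a power-saving error term (Theorem \ref{even}). The same result holds for symplectic groups, and a qualitative version holds for alternating groups (Theorem \ref{alt}).

For odd $d$ we prove mixing along all $g$ with reducible characteristic polynomial (Theorem \ref{odd}). This gives, for every $d$ and $k$, a Khintchine-type recurrence theorem and a power-saving Szemer\'edi theorem in $\SL_d(\F_q)$.

The proofs share a viewpoint with work of Ackelsberg, Bergelson, and Shalom. The eigenvalues of a non-ergodic subgroup action are invariant functions, and one should determine which of them can contribute to a multiple average. We do this for the left and right actions of a torus, and so reduce the problem to one about circles in the plane $\F_q^2$.
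\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a finite group. A \emph{progression of length $k$} in $G$ is a tuple $(x,xg,\dots,xg^{k-1})$ with $x,g\in G$. We write $\E$ for an average over a finite set, and we call a complex-valued function \emph{bounded} if its modulus is at most $1$. For $f_0,\dots,f_{k-1}:G\to\C$ and $g\in G$, put
\[
\Err_g(f_0,\dots,f_{k-1}):=\Big|\E_{x\in G}\prod_{j=0}^{k-1}f_j(xg^j)-\prod_{j=0}^{k-1}\E f_j\Big|.
\]
Progressions of length $k$ are \emph{mixing} in a sequence of groups if $\E_{g\in G}\Err_g\to0$ along the sequence, uniformly over bounded $f_0,\dots,f_{k-1}$.

\subsection{Mixing and large intersections}

In abelian groups, mixing already fails for $k=2$, because of characters. A weaker property is that a set of density $\alpha$ has, for many $g$, at least about $\alpha^k|G|$ progressions with common difference $g$. For ergodic $\mathbb Z$-actions, Bergelson, Host, and Kra \cite{BHK} proved this \emph{large intersections property} for $k\le4$, and an example of Ruzsa in the same paper shows that it fails for $k\ge5$. We refer to \cite{ABS} for other abelian groups and to \cite{SSZ} for the finitary problem.

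Groups that are far from abelian behave differently. Gowers \cite{G08} called a group \emph{quasirandom} if it has no nontrivial representation of small dimension. He showed that progressions of length $2$ are mixing in such groups and asked about length $3$. Tao answered this for special linear groups, and obtained a partial result for length $4$.

\begin{thm}[\cite{T}]\label{tao}~
\begin{enumerate}
\item For fixed $d\ge2$, progressions of length $3$ are mixing in $\SL_d(\F_q)$ as $q\to\infty$, with a power-saving error term.
\item Progressions of length $4$ are mixing in $\SL_2(\F_q)$ if the average is restricted to those $g$ that are diagonalizable over $\F_q$.
\end{enumerate}
\end{thm}

The asymptotic count of progressions of length $3$ was extended to all nonabelian finite simple groups by Peluse \cite{P18}, and to all quasirandom groups by Bhangale, Harsha, and Roy \cite{BHR}. For longer progressions, Tao proposed the following.

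\begin{conj}[\cite{T}]\label{conj}
For all $d\ge2$ and $k\ge2$, progressions of length $k$ are mixing in $\SL_d(\F_q)$ as $q\to\infty$.
\end{conj}

The proof of Theorem \ref{tao}(2) takes place in a Borel subgroup containing $g$. It therefore does not apply to the elements with no eigenvector over $\F_q$, which make up about half of $\SL_2(\F_q)$. It also uses the multidimensional Szemer\'edi theorem and gives no power saving. To our knowledge, Conjecture \ref{conj} was not known for any pair $(d,k)$ with $k\ge4$.

\subsection{Main results}

Our first theorem settles Conjecture \ref{conj} for $\SL_2(\F_q)$ and for every other even $d$. The characteristic of $\F_q$ is arbitrary.

\begin{thm}\label{even}
For every $k\ge2$ there is $c=c(k)>0$ with the following property. Let $d\ge2$ be even, and let $G=\SL_d(\F_q)$ or $G=\Symp_d(\F_q)$. Then all bounded $f_0,\dots,f_{k-1}:G\to\C$ satisfy
\[
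\E_{g\in G}\Err_g(f_0,\dots,f_{k-1})\ll_{k,d}q^{-c}.
\]
\end{thm}

For odd $d$, the method covers all but one of the conjugacy classes of maximal tori.

\begin{thm}\label{odd}
Let $k\ge2$, let $d\ge3$ be odd, and let $\Omega$ be the set of elements of $G=\SL_d(\F_q)$ whose characteristic polynomial is reducible over $\F_q$. Then $|\Omega|\ge(1-1/d)|G|$, and all bounded $f_0,\dots,f_{k-1}:G\to\C$ satisfy
\[
\E_{g\in\Omega}\Err_g(f_0,\dots,f_{k-1})\ll_{k,d}q^{-c},
\]
where $c=c(k)>0$.
\end{thm}

We do not prove Conjecture \ref{conj} in full for odd $d$. What remains of it is the following.

\begin{quest}
Let $d\ge3$ be odd and $k\ge4$. Does $\E_{g\notin\Omega}\Err_g$ tend to $0$ as $q\to\infty$, uniformly over bounded functions?
\end{quest}

The estimate behind these theorems applies to any group with suitably placed copies of $\SL_2(\F_q)$. This also allows us to treat permutation groups.

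\begin{thm}\label{alt}
For every $k\ge2$, progressions of length $k$ are mixing in the alternating groups $\Alt(n)$ as $n\to\infty$.
\end{thm}

\subsection{Applications to large intersections and Szemer\'edi's theorem}

The next consequence holds for every $d$.

\begin{cor}\label{khintchine}
Let $d,k\ge2$. There are $c=c(k)>0$ and $q_0=q_0(k,d)$ such that, for $q\ge q_0$ and every set $E\subseteq G=\SL_d(\F_q)$ of density $\alpha$, the following hold.
\begin{enumerate}[(i)]
\item The set
\[
\big\{g\in G:\ |E\cap Eg^{-1}\cap\dots\cap Eg^{-(k-1)}|\ge(\alpha^k-q^{-c})|G|\big\}
\]
has density at least $1-q^{-c}$ if $d$ is even, and at least $1-1/d-q^{-c}$ if $d$ is odd.
\item If $\alpha>q^{-c/k}$, then $E$ contains a progression with $k$ distinct terms.
\end{enumerate}
\end{cor}

Thus neither Ruzsa's example nor Behrend's construction of progression-free sets of size $|G|^{1-o(1)}$ has an analogue in these groups.

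\subsection{Preliminary remarks on characteristic factors}

Let $T$ be a torus containing $g$. The Cauchy--Schwarz inequality bounds our averages by Gowers norms along the cosets of $T$. In ergodic language, a Host--Kra factor for the action of $T$ on $G$ is characteristic. This action is far from ergodic, and the factor is very large.

Ackelsberg, Bergelson, and Shalom \cite[Section 3]{ABS} met this difficulty for subgroups of infinite index in an abelian group. The Kronecker factor of the subgroup is generated by eigenfunctions whose eigenvalues are invariant functions rather than constants. Their key observation is that most of these eigenvalues make no contribution, and that those which remain come from the action of the whole group.

Our argument has an analogous step. For the Gowers norm of order $s$ along $T$, the role of the eigenvalue is played by the $T$-invariant part of an $(s-1)$-fold multiplicative derivative. We show that it may be replaced by a constant (Proposition \ref{eigen}), and that constant eigenvalues are excluded by quasirandomness (Lemma \ref{constant}).

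Two further observations make this work. First, a left coset of a torus is a right coset of a conjugate torus. The reduction can therefore be made once on each side, and this leaves functions on a space of double cosets. Second, for $\SL_2$ this space is essentially a plane in which the cosets become circles (Lemma \ref{twosided}). The family of circles is invariant under translations of the plane, a symmetry that is not present in the group.

We use several ideas from earlier work. Passing to cosets of a subgroup and averaging over its conjugates is taken from Tao \cite{T}. Lemma \ref{interchange} is a form of the dual--difference interchange of Peluse \cite{P19} and Peluse and Prendiville \cite{PP}, and Section \ref{circles} is an instance of their degree-lowering method. The use of this interchange to produce invariant functions, and so improve the controlling seminorm, follows the seminorm smoothing of Frantzikinakis and Kuca \cite{FK}.

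\subsection{Structure of the paper}

Section \ref{prelim} introduces the seminorms and their dual functions. Section \ref{circles} treats circles in the plane. In Section \ref{tori} we prove the main uniformity estimate. Theorems \ref{even} and \ref{odd} and Corollary \ref{khintchine} are deduced in Section \ref{linear}, and Theorem \ref{alt} in Section \ref{permutations}.

\section{Preliminaries}\label{prelim}

Inner products and the norm $\|\cdot\|_2$ are taken with respect to the uniform probability measure. We write $\mC$ for complex conjugation. In Sections \ref{prelim}--\ref{tori}, the exponent $c\in(0,1)$ depends only on the integer $s\ge1$ and may decrease from one occurrence to the next. Implied constants depend only on $s$ unless indicated. We use H\"older's and Jensen's inequalities freely to move powers past averages.

\subsection{Gowers norms}

Let $A$ be a finite abelian group, written multiplicatively. For $F:A\to\C$ and $h\in A$, put $\Delta_hF(a)=F(a)\overline{F(ha)}$. For $h\in A^s$, put $\Delta_h=\Delta_{h_1}\cdots\Delta_{h_s}$, and write $h^\omega=h_1^{\omega_1}\cdots h_s^{\omega_s}$ for $\omega\in\{0,1\}^s$. The Gowers norm \cite{G01} is given by
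\begin{equation}\label{gowers}
\|F\|_{U^s(A)}^{2^s}=\E_{a\in A,\,h\in A^s}\prod_{\omega\in\{0,1\}^s}\mC^{|\omega|}F(ah^\omega)=\E_{h\in A^{s-1}}|\E\Delta_hF|^2.
\end{equation}
It is a seminorm, and it is unchanged by translation and by composition with a surjective homomorphism. If the $2^s$ copies of $F$ in \eqref{gowers} are replaced by functions $F_\omega$, then the average has modulus at most $\prod_\omega\|F_\omega\|_{U^s(A)}$. This is the Gowers--Cauchy--Schwarz inequality. For bounded $F$ one also has
\begin{equation}\label{U2}
\|F\|_{U^2(A)}^2\le\max_{\chi\in\widehat A}|\langle F,\chi\rangle|.
\end{equation}

The following standard lemma results from $j$ applications of the Cauchy--Schwarz inequality.

\begin{lem}[cf. \cite{GT}, Appendix B]\label{box}
Let $\Phi,b_1,\dots,b_j$ be bounded functions on $A^j$, where $b_i$ does not depend on the $i$-th variable. Then
\[
\Big|\E_{u\in A^j}\Phi(u)\prod_{i=1}^jb_i(u)\Big|^{2^j}\le\E_{u,h\in A^j}\prod_{\omega\in\{0,1\}^j}\mC^{|\omega|}\Phi(u_1h_1^{\omega_1},\dots,u_jh_j^{\omega_j}).
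\]
If $\Phi(u)=F(u_1\cdots u_j)$, the right-hand side equals $\|F\|_{U^j(A)}^{2^j}$.
\end{lem}

We will use the fact that the cube $(ah^\omega)_\omega$ in \eqref{gowers} has the same distribution as
\begin{equation}\label{cube}
\Big(\prod_{i:\,\omega_i=0}u_i\prod_{i:\,\omega_i=1}v_i\Big)_{\omega\in\{0,1\}^s},\qquad u,v\in A^s.
\end{equation}

\subsection{Actions of abelian subgroups}

Now let $A$ be an abelian subgroup of a finite group $X$, acting by left multiplication. For $f:X\to\C$ and $h\in A$ we again put $\Delta_hf(x)=f(x)\overline{f(hx)}$, and we define
\[
\|f\|_{U^s(A)}^{2^s}:=\E_{x\in X}\|a\mapsto f(ax)\|_{U^s(A)}^{2^s}=\E_{h\in A^s}\E\Delta_hf.
\]
The orthogonal projection onto the left $A$-invariant functions is $E(f|\mI_A)(x)=\E_{a\in A}f(ax)$. Thus $\|f\|_{U^1(A)}=\|E(f|\mI_A)\|_2$.

\subsection{Averaged seminorms and dual functions}

\begin{defn}\label{averaged}
Let $X$ be a finite group and $S$ a finite abelian group. Let $\gamma:S\to X$ be a random map such that $x\gamma$ has the same distribution as $\gamma$ for every $x\in X$. For $f:X\to\C$, define the seminorm $[f]_s$ by
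\[
[f]_s^{2^s}:=\E_\gamma\|f\circ\gamma\|_{U^s(S)}^{2^s}.
\]
Choose $t\in S$ and $h\in S^s$ uniformly and independently of $\gamma$, and put $\theta_\omega=\gamma(t)^{-1}\gamma(th^\omega)$. The \emph{dual function} of $f$ (of order $s$) is
\[
\mD f(x):=\E_\theta\prod_{\omega\ne0}\mC^{|\omega|+1}f(x\theta_\omega).
\]
\end{defn}

By the invariance assumption, $\gamma(t)$ is uniform in $X$ and independent of $\theta$. Hence
\begin{equation}\label{duality}
\langle\psi,\mD f\rangle=\E_{\gamma,t,h}\,\psi(\gamma(t))\prod_{\omega\ne0}\mC^{|\omega|}f(\gamma(th^\omega)).
\end{equation}

\begin{lem}\label{basic}
Let $f$ be bounded. Then $\mD f$ is bounded, and:
\begin{enumerate}[(i)]
\item $|\langle\psi,\mD f\rangle|\le[\psi]_s$ for every $\psi:X\to\C$;
\item $[f]_s^{2^s}\le\E|f|$ and $[f]_s^{2^{s+1}}\le[\mD f]_s$;
\item $\E\mD f=\E f$ if $s=1$, and $|\E\mD f|\le[f]_{s-1}$ if $s\ge2$.
\end{enumerate}
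\end{lem}

\begin{proof}
Part (i) follows from \eqref{duality} and the Gowers--Cauchy--Schwarz inequality.

For (ii), note that $[f]_s^{2^s}=\langle f,\mD f\rangle$. This is at most $\E|f|$. Its square is at most $\langle\mD f,\mD f\rangle$, which is at most $[\mD f]_s$ by (i).

The case $s=1$ of (iii) is immediate. For $s\ge2$, take $\psi=1$ in \eqref{duality} and parametrize the cube by \eqref{cube}. Fix $\gamma$, $v$ and $u_s$. The only vertex $\omega\ne0$ that depends on all of $u_1,\dots,u_{s-1}$ is $(0,\dots,0,1)$. By Lemma \ref{box}, the average over these variables has modulus at most $\|f\circ\gamma\|_{U^{s-1}(S)}$. Averaging gives (iii).
\end{proof}

The next lemma moves derivatives from the outside of a dual function to the inside.

\begin{lem}[cf. \cite{P19,PP}]\label{interchange}
Let $A\le X$ be abelian, let $1\le r\le m$, and let $f$ be bounded. Then
\[
\|\mD f\|_{U^m(A)}^{4^m}\le\E_{h\in A^{m-r}}\|\mD(\Delta_hf)\|_{U^r(A)}.
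\]
\end{lem}

\begin{proof}
Put $j=m-r$. The case $j=0$ is trivial, so assume $j\ge1$. Write $\mD f=\E_\theta F_\theta$, where $F_\theta$ is the product in Definition \ref{averaged}. Left and right multiplication commute, so
\begin{equation}\label{commute}
\E_\theta\Delta_hF_\theta=\mD(\Delta_hf).
\end{equation}

Fix $x\in X$ and put $\varepsilon_x=\|a\mapsto\mD f(ax)\|_{U^m(A)}$. Parametrize the cube by \eqref{cube}, expand the factor with $\omega=0$, and fix the best value of $v$. This gives
\[
\varepsilon_x^{2^m}\le\Big|\E_\theta\E_{u\in A^m}F_\theta(u_1\cdots u_mx)\prod_{i=1}^mb_i(u)\Big|,
\]
where $b_i$ is bounded and depends neither on $u_i$ nor on $\theta$. For fixed $\theta,u_{j+1},\dots,u_m$, apply Lemma \ref{box} in the variables $u_1,\dots,u_j$ to the function $F_\theta(u_1\cdots u_mx)\prod_{i>j}b_i(u)$. Averaging and using \eqref{commute}, we obtain
\[
\varepsilon_x^{2^{m+j}}\le\E_{h\in A^j}\E_{u\in A^m}\mD(\Delta_hf)(u_1\cdots u_mx)\prod_{i>j}b_{i,h}(u),
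\]
where $b_{i,h}$ is bounded and does not depend on $u_i$. By Lemma \ref{box} in the last $r$ variables, the right-hand side is at most
\[
\E_{h\in A^j}\|a\mapsto\mD(\Delta_hf)(ax)\|_{U^r(A)}.
\]
Now average over $x$ and use $2^{m+j}\le4^m$.
\end{proof}

Our main instance of Definition \ref{averaged} is the following. If $S$ is an abelian subgroup of $X$, take $\gamma(t)=xty$ with $x,y\in X$ uniform and independent. We denote the resulting seminorm by $[f]_{s,S}$, so that
\begin{equation}\label{cosets}
[f]_{s,S}^{2^s}=\E_{x,y\in X}\|t\mapsto f(xty)\|_{U^s(S)}^{2^s}=\E_A\|f\|_{U^s(A)}^{2^s},
\end{equation}
where $A=xSx^{-1}$ is a uniformly random conjugate of $S$. This seminorm is invariant under left translation, right translation and inversion. Here $\theta_\omega=y^{-1}h^\omega y$, so the distribution of $\theta$ is invariant under simultaneous conjugation. It follows that $\mD$ commutes with right translations.

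\subsection{Character estimates}

For $\sigma$ in a finite group $G$, put
\[
M_\sigma f(x):=\E_{y\in G}f(xy^{-1}\sigma y).
\]
By Schur's lemma, $M_\sigma$ acts on the $\chi$-isotypic component of the right regular representation as the scalar $\chi(\sigma)/\chi(1)$. We need two known results.

\begin{thm}[\cite{G08}; see also \cite{BNP}]\label{quasirandom}
If $F:\SL_2(\F_q)\to\C$ is bounded and $\E F=0$, then
\[
\E_v\big|\E_wF(w)\overline{F(wv)}\big|^2\le\frac2{q-1}.
\]
\end{thm}

\begin{thm}[Gluck \cite{Gl}]\label{gluck}
Let $G=\SL_d(\F_q)$ or $\Symp_d(\F_q)$. If $\chi$ is a nontrivial irreducible character of $G$ and $\sigma$ is not central, then $|\chi(\sigma)|\ll_dq^{-1/2}\chi(1)$.
\end{thm}

\section{Uniformity along circles}\label{circles}

Throughout this section and the next, $K$ is one of two $\F_q$-algebras with an involution $z\mapsto\bar z$. In the \emph{split} case, $K=\F_q\times\F_q$ and the involution exchanges the coordinates. In the \emph{non-split} case, $K=\F_{q^2}$ and $\bar z=z^q$. The \emph{unit circle}
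\[
C:=\{t\in K:t\bar t=1\}
\]
is a cyclic group of order $q-1$ or $q+1$, respectively. The following facts hold in both cases.
\begin{itemize}
\item An element $z$ is invertible if and only if $z\bar z\ne0$.
\item For $\lambda\in\F_q^\times$, the solutions of $z\bar z=\lambda$ form one coset of $C$. The equation $z\bar z=0$ has fewer than $2q$ solutions.
\item The difference of two distinct elements of $C$ is invertible.
\end{itemize}

In this section we use Definition \ref{averaged} with $X=(K,+)$, $S=C$ and $\gamma(t)=\alpha+\beta t$, where $\alpha,\beta\in K$ are uniform and independent. That is,
\begin{equation}\label{circlenorm}
[\Psi]_s^{2^s}=\E_{\alpha,\beta\in K}\|t\mapsto\Psi(\alpha+\beta t)\|_{U^s(C)}^{2^s}.
\end{equation}

\begin{prop}\label{plane}
Every bounded $\Psi:K\to\C$ satisfies $[\Psi]_s\ll|\E\Psi|^c+q^{-c}$.
\end{prop}

We first treat characters and obtain control by an additive Gowers norm.

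\begin{lem}\label{planestart}~
\begin{enumerate}[(i)]
\item If $\chi$ is a nontrivial character of $(K,+)$, then $[\chi]_s\ll q^{-c}$.
\item If $\Psi$ is bounded, then $[\Psi]_s^{2^s}\le\|\Psi\|_{U^{2^s-1}(K)}+O(1/q)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We have
\[
[\chi]_s^{2^s}=\E_{t\in C,\,h\in C^s}\E_{\beta\in K}\chi\Big(\beta t\prod_{i=1}^s(1-h_i)\Big).
\]
The inner average vanishes unless some $h_i$ equals $1$, which has probability at most $s/|C|$.

(ii) With probability $1-O(1/q)$, the points $t_\omega=th^\omega$ are distinct. Fix such $t$ and $h$, and consider
\[
\E_{\alpha,\beta}\prod_\omega\mC^{|\omega|}\Psi(\alpha+\beta t_\omega).
\]
Introduce a variable $u_\omega\in K$ for each $\omega\ne0$ and substitute
\[
\alpha\mapsto\alpha-\sum_{\omega\ne0}\frac{t_\omega u_\omega}{t_0-t_\omega},\qquad\beta\mapsto\beta+\sum_{\omega\ne0}\frac{u_\omega}{t_0-t_\omega}.
\]
The factor indexed by $\omega\ne0$ does not depend on $u_\omega$, and the remaining factor is $\Psi(\alpha+\beta t_0+\sum_\omega u_\omega)$. Average over the $u_\omega$ and apply Lemma \ref{box}.
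\end{proof}

\begin{proof}[Proof of Proposition \ref{plane}]
We use induction on $s$. For $m\ge1$, consider the statement
\begin{equation}\label{Bm}
[\Psi]_s\ll\|\Psi\|_{U^m(K)}^c+q^{-c}\quad\text{for all bounded }\Psi.
\end{equation}
It holds for $m=2^s-1$ by Lemma \ref{planestart}(ii), and the proposition is the case $m=1$. In particular, the proposition holds for $s=1$.

Let $s\ge2$, and assume \eqref{Bm} for some $m$ with $2\le m\le2^s-1$. We prove it for $m-1$. Apply in turn Lemma \ref{basic}(ii), the estimate \eqref{Bm} for $\mD\Psi$, and Lemma \ref{interchange} with $r=2$. This gives
\begin{equation}\label{lower}
[\Psi]_s\ll\Big(\E_{h\in K^{m-2}}\|\mD(\Delta_h\Psi)\|_{U^2(K)}\Big)^c+q^{-c},
\end{equation}
where the derivatives are additive.

By Lemmas \ref{basic}(i) and \ref{planestart}(i), every nontrivial Fourier coefficient of $\mD(\Delta_h\Psi)$ is $O(q^{-c})$. By Lemma \ref{basic}(iii) and the induction hypothesis, the trivial coefficient has modulus at most
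\[
[\Delta_h\Psi]_{s-1}\ll|\E\Delta_h\Psi|^c+q^{-c}.
\]
Insert these bounds into \eqref{U2} and then into \eqref{lower}. Since
\[
\E_{h\in K^{m-2}}|\E\Delta_h\Psi|^2=\|\Psi\|_{U^{m-1}(K)}^{2^{m-1}},
\]
we obtain \eqref{Bm} for $m-1$. After $2^s-2$ such steps we reach $m=1$.
\end{proof}

\section{Uniformity along tori}\label{tori}

We want to show that $[f]_{s,S}$ is small when $S$ is a torus and $f$ has mean zero. Quasirandomness alone does not imply this for every large abelian subgroup. The following example shows what can go wrong, and also suggests the proof.

\begin{example}
Let $U\le\SL_2(\F_q)$ be the upper unitriangular group, let $\chi$ be a nontrivial additive character of $\F_q$, and put $f(x)=\chi(x_{11})$. Then $\E f=O(1/q)$. On the other hand, the entries of $xuy$ are affine functions of the upper right entry of $u\in U$, so $[f]_{2,U}=1$.

For the left action of $U$ we have $f(ux)=\chi(u_{12}x_{21})f(x)$. Thus $f$ is an eigenfunction whose eigenvalue is a non-constant invariant function. The function $\chi(x_{21})$ again has seminorm $1$ and small mean, and it is $U$-invariant on both sides.
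\end{example}

In general, an obstruction to uniformity is inherited by its eigenvalues, which have more invariance. We will show that, for tori, no obstruction is invariant on both sides.

\subsection{The model group}

Let
\[
N:=\{(a,b)\in K^2:a\bar a-b\bar b=1\},\qquad(a,b)(a',b'):=(aa'+b\bar b',\,ab'+b\bar a').
\]
Then $N\cong\SL_2(\F_q)$. In the non-split case, $(a,b)$ corresponds to the $\F_q$-linear map $z\mapsto az+b\bar z$ of $K$. In the split case, $((a_1,a_2),(b_1,b_2))$ corresponds to the matrix $\left(\begin{sm allmatrix}a_1&b_1\\b_2&a_2\end{smallmatrix}\right)$.

Each $t\in C$ defines an automorphism $(a,b)\mapsto(a,tb)$ of $N$, and
\begin{equation}\label{square}
(t,0)(a,b)(t,0)^{-1}=(a,t^2b).
\end{equation}

Let $S$ be a finite abelian group with a surjective homomorphism $\rho:S\to C$. Form the semidirect product
\[
H:=N\rtimes S,\qquad t(a,b)t^{-1}=(a,\rho(t)b)\quad(t\in S).
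\]
For $f:H\to\C$, write $[f]_s=[f]_{s,S}$, let $\mD f$ be the associated dual function, and put
\[
Pf(x):=\E_{v\in N}f(xv).
\]
Since Gowers norms are translation invariant, $x$ and $y$ in \eqref{cosets} may be restricted to $N$.

\begin{thm}\label{uniform}
Every bounded $f:H\to\C$ satisfies $[f]_s\ll\|Pf\|_2^c+q^{-c}$.
\end{thm}

In other words, the factor of $N$-invariant functions is characteristic for these seminorms.

\subsection{Functions invariant on both sides}

\begin{lem}\label{twosided}
Let $A$ and $B$ be conjugates of $S$. If $\psi:H\to\C$ is bounded, left $A$-invariant and right $B$-invariant, then $[\psi-\E\psi]_s\ll q^{-c}$.
\end{lem}

\begin{proof}
After translating on both sides, subtracting the mean and dividing by $2$, we may assume that $A=B=S$ and $\E\psi=0$. Then $\psi((a,b)t)=\psi((a,b))$ for $t\in S$, and this value does not change when $b$ is multiplied by an element of $C$.

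If $a\notin C$, the elements $b$ with $(a,b)\in N$ form one coset of $C$. Hence there is a bounded $\Psi:K\to\C$, vanishing on $C$, such that
\[
\psi((a,b)t)=\Psi(a)\qquad\text{whenever }a\notin C.
\]
The elements with $a\in C$ have density $O(1/q)$, and each $a\notin C$ occurs equally often. Therefore $\E\Psi=O(1/q)$. By Lemma \ref{basic}(ii) and the triangle inequality, it suffices to bound the seminorm of $\psi'((a,b)t):=\Psi(a)$.

For $x=(a,b)$ and $y=(a',b')$ in $N$, we have $xty=(a,b)(a',\rho(t)b')t$. So
\[
\psi'(xty)=\Psi\big(\alpha+\beta\rho(t)^{-1}\big),\qquad\alpha=aa',\quad\beta=b\bar b'.
\]
Since $\rho$ is surjective,
\begin{equation}\label{pushforward}
[\psi']_s^{2^s}=\E_{x,y\in N}\|t\mapsto\Psi(\alpha+\beta t)\|_{U^s(C)}^{2^s}.
\end{equation}

With probability $1-O(1/q)$, all of $a,b,a',b'$ are invertible. Fix invertible $\alpha$ and $\beta$. The numbers $\lambda=a\bar a$ and $\lambda'=a'\bar a'$ satisfy
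\[
\lambda\lambda'=\alpha\bar\alpha,\qquad(\lambda-1)(\lambda'-1)=\beta\bar\beta.
\]
Their sum and product are thus determined, so there are at most two choices for $\lambda$. Given $\lambda$, there are $|C|$ choices for each of $a$ and $b$, and these determine $a'$ and $b'$. The pair $(\alpha,\beta)$ therefore has probability at most $2|C|^2/|N|^2\ll q^{-4}$.

The quantity averaged in \eqref{pushforward} lies in $[0,1]$. Consequently, \eqref{pushforward} is at most a constant multiple of \eqref{circlenorm}, plus $O(1/q)$. Proposition \ref{plane} completes the proof.
\end{proof}

\subsection{Contribution of the eigenvalues}

In this subsection we fix $s\ge1$. If $s\ge2$, we assume that Theorem \ref{uniform} holds for $s-1$. As in \eqref{cosets}, $A$ denotes a random conjugate of $S$. We begin with the constant eigenvalues.

\begin{lem}\label{constant}
If $f$ is bounded and $Pf=0$, then
\[
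\E_A\E_{h\in A^{s-1}}|\E\mD(\Delta_hf)|\ll q^{-c}.
\]
\end{lem}

\begin{proof}
If $s=1$, the left-hand side is $|\E f|=0$. Let $s\ge2$. By Lemma \ref{basic}(iii) and Theorem \ref{uniform} for $s-1$,
\[
|\E\mD(\Delta_hf)|\le[\Delta_hf]_{s-1}\ll\|P\Delta_hf\|_2^c+q^{-c}.
\]
For $v\in N$, put $f_v(x)=f(x)\overline{f(xv)}$. The derivatives $\Delta_h$ act on the left, so $\|P\Delta_hf\|_2^2=\E_{v\in N}\E\Delta_hf_v$. Using \eqref{cosets} and Theorem \ref{uniform} for $s-1$ once more,
\[
\E_A\E_{h\in A^{s-1}}\|P\Delta_hf\|_2^2=\E_{v\in N}[f_v]_{s-1}^{2^{s-1}}\ll\big(\E_{v\in N}\|Pf_v\|_2^2\big)^c+q^{-c}.
\]
For each $x\in H$, the function $w\mapsto f(xw)$ has mean zero on $N$. Theorem \ref{quasirandom} therefore gives
\[
\E_{v\in N}\|Pf_v\|_2^2=\E_{x\in H}\E_{v\in N}\big|\E_{w\in N}f(xw)\overline{f(xwv)}\big|^2\le\frac2{q-1}.\qedhere
\]
\end{proof}

The next proposition reduces the study of a function to that of its eigenvalues.

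\begin{prop}\label{eigen}
Let $B$ be a subgroup of $H$, and let $\delta\ge0$. Suppose that $[\psi-\E\psi]_s\le\delta$ for every bounded $\psi$ that is right $B$-invariant and left invariant under some conjugate of $S$. Then every bounded right $B$-invariant function $f$ with $Pf=0$ satisfies
\[
[f]_s\ll\delta^c+q^{-c}.
\]
\end{prop}

\begin{proof}
For a conjugate $A$ of $S$ and $h\in A^{s-1}$, put
\[
\psi_{A,h}:=E\big(\mD(\Delta_hf)\,\big|\,\mI_A\big).
\]
By Lemma \ref{basic}(ii), \eqref{cosets} and Lemma \ref{interchange} with $m=s$ and $r=1$,
\begin{equation}\label{eigenbound}
[f]_s^{2\cdot8^s}\le[\mD f]_s^{4^s}\le\E_A\|\mD f\|_{U^s(A)}^{4^s}\le\E_A\E_{h\in A^{s-1}}\|\psi_{A,h}\|_2.
\end{equation}

The function $\psi_{A,h}$ is bounded and left $A$-invariant. It is also right $B$-invariant, because $\Delta_h$, $\mD$ and $E(\cdot|\mI_A)$ all commute with right translations. Its mean is $\E\mD(\Delta_hf)$. By Lemma \ref{basic}(i) and the hypothesis,
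\begin{align*}
\|\psi_{A,h}\|_2^2&=\langle\psi_{A,h},\mD(\Delta_hf)\rangle\\
&=\langle\psi_{A,h}-\E\psi_{A,h},\mD(\Delta_hf)\rangle+|\E\mD(\Delta_hf)|^2\\
&\le\delta+|\E\mD(\Delta_hf)|^2.
\end{align*}
Substitute this into \eqref{eigenbound} and apply Lemma \ref{constant}.
\end{proof}

\subsection{Proof of Theorem \ref{uniform}}

We use induction on $s$, so the results of the preceding subsection are available.

First let $B$ be a conjugate of $S$. By Lemma \ref{twosided}, the hypothesis of Proposition \ref{eigen} holds with $\delta\ll q^{-c}$. Since $N$ is normal and $H=NB$, every right $B$-invariant function $\psi$ has $P\psi=\E\psi$. The proposition, applied to $(\psi-\E\psi)/2$, gives
\begin{equation}\label{onesided}
[\psi-\E\psi]_s\ll q^{-c}
\end{equation}
for every bounded $\psi$ that is right invariant under a conjugate of $S$.

The seminorm is invariant under inversion, so \eqref{onesided} also holds for bounded functions that are left invariant under a conjugate of $S$. This is the hypothesis of Proposition \ref{eigen} for the trivial subgroup $B$. Hence $[f]_s\ll q^{-c}$ for every bounded $f$ with $Pf=0$.

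For general bounded $f$, apply this to $(f-Pf)/2$ and use $[Pf]_s^{2^s}\le\|Pf\|_2$. \qed

\subsection{Transfer to other groups}

\begin{cor}\label{transfer}
Let $G$ be a finite group and $e$ a positive integer. Let $\pi:N\to G$ and $\iota:C\to G$ be homomorphisms such that
\begin{equation}\label{relation}
\iota(t)\pi(a,b)\iota(t)^{-1}=\pi(a,t^eb)\qquad(t\in C,\ (a,b)\in N).
\end{equation}
Then every bounded $f:G\to\C$ satisfies
\[
[f]_{s,\iota(C)}\ll_{s,e}\big(\E_{v\in N}\langle M_{\pi(v)}f,f\rangle\big)^c+q^{-c}.
\]
\end{cor}

\begin{proof}
Let $\tau$ generate $C$. Take $S=\langle\sigma\rangle$ cyclic of order $e|C|$, with $\rho(\sigma)=\tau$, and put $S_0=\langle\sigma^e\rangle$. By \eqref{relation}, the formula $\Pi(v\sigma^{ej})=\pi(v)\iota(\tau)^j$ defines a homomorphism $\Pi:N\rtimes S_0\to G$. For $x,y\in G$, define $F_{x,y}:H\to\C$ to be $f(x\Pi(\cdot)y)$ on $N\rtimes S_0$ and $0$ elsewhere.

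A function $F$ on $S$ that is supported on $S_0$ satisfies $\|F\|_{U^s(S)}^{2^s}=e^{-s-1}\|F\|_{U^s(S_0)}^{2^s}$. Applying this to $t\mapsto F_{x,y}(vtw)$ for $v,w\in N$, we get
\[
\E_{x,y\in G}[F_{x,y}]_s^{2^s}=e^{-s-1}[f]_{s,\iota(C)}^{2^s}.
\]
Also,
\[
\E_{x,y}\|PF_{x,y}\|_2^2=e^{-1}\E_{x,y}\big|\E_{v\in N}f(x\pi(v)y)\big|^2=e^{-1}\E_{v\in N}\langle M_{\pi(v)}f,f\rangle.
\]
Apply Theorem \ref{uniform} to each $F_{x,y}$ and average.
\end{proof}

\section{Proof of Theorems \ref{even} and \ref{odd}}\label{linear}

From now on, exponents $c$ depend only on $k$.

\subsection{Reduction to uniformity norms}

Telescoping writes
\[
\prod_jf_j(xg^j)-\prod_j\E f_j
\]
as a sum of $k$ products, each containing a factor $f_i-\E f_i$. In proving Theorems \ref{even}, \ref{odd} and \ref{alt}, we may therefore assume that some $f_i$ has mean zero.

For bounded functions $f_0,\dots,f_{k-1}$ on a finite group $G$, define the class function
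\[
I(g):=\E_{y\in G}\Big|\E_{x\in G}\prod_jf_j\big(x(y^{-1}gy)^j\big)\Big|=\E_y\Big|\E_x\prod_jf_j(xg^jy)\Big|.
\]
Put $R=(k-1)!$. For an abelian group $A$, write $A^{(R)}=\{a^R:a\in A\}$.

\begin{lem}\label{vonneumann}
If $A\le G$ is abelian and $g$ centralizes $A$, then for every $i$,
\[
\E_{a\in A}I(ga)\le[f_i]_{k,A^{(R)}}.
\]
\end{lem}

\begin{proof}
For a suitable bounded function $w$, the left-hand side equals
\[
\E_{x,y,a}\,w(a,y)\prod_jf_j\big(x(ga)^jy\big).
\]
Put $m_j=R/(i-j)$ for $j\ne i$. Introduce $u_0,\dots,u_{k-1}\in A$ and substitute
\[
a\mapsto a\prod_{j\ne i}u_j^{m_j},\qquad x\mapsto x\,u_i^R\prod_{j\ne i}u_j^{-jm_j}.
\]
The weight $w$ does not depend on $u_i$, and for $j\ne i$ the factor containing $f_j$ does not depend on $u_j$. The remaining factor is
\[
f_i\big(x(u_0\cdots u_{k-1})^R(ga)^iy\big).
\]
Apply Lemma \ref{box} for fixed $x,y,a$, and then average.
\end{proof}

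For an abelian subgroup $T\le G$, let $\Omega_T$ be the union of its conjugates. Each $g\in\Omega_T$ equals $y^{-1}ty$ for at least $|T|$ pairs $(t,y)\in T\times G$. Hence, for every nonnegative function $\Phi$,
\begin{equation}\label{weyl}
\frac1{|G|}\sum_{g\in\Omega_T}\Phi(g)\le\E_{t\in T}\E_{y\in G}\Phi(y^{-1}ty).
\end{equation}

Now let $G$ be $\SL_d(\F_q)$ or $\Symp_d(\F_q)$. Call an abelian subgroup $T$ \emph{admissible} if, for the groups $N$ and $C$ associated with some algebra $K$ over a field of order $q'\ge q$, there are an injective homomorphism $\pi:N\to G$ and a homomorphism $\iota:C\to T$ satisfying \eqref{relation} with $1\le e\le d$.

\begin{prop}\label{admissible}
If $T$ is admissible and $\E f_i=0$, then
\[
\frac1{|G|}\sum_{g\in\Omega_T}\Err_g(f_0,\dots,f_{k-1})\ll_{k,d}q^{-c}.
\]
\end{prop}

\begin{proof}
Put $A=\iota(C)$. By \eqref{weyl} and Lemma \ref{vonneumann}, the left-hand side is at most
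\[
\E_{t\in T}I(t)=\E_{t\in T}\E_{a\in A}I(ta)\le[f_i]_{k,A^{(R)}}.
\]
The homomorphism $t\mapsto\iota(t)^R$ has image $A^{(R)}$ and satisfies \eqref{relation} with exponent $eR$. At most two elements of $\pi(N)$ are central in $G$, so Theorem \ref{gluck} gives
\[
\E_{v\in N}\langle M_{\pi(v)}f_i,f_i\rangle\ll_dq^{-1/2}.
\]
The result follows from Corollary \ref{transfer}.
\end{proof}

\subsection{Special linear groups}

Let $G=\SL_d(\F_q)$. For a partition $\lambda=(d_1,\dots,d_l)$ of $d$, identify $\F_q^d$ with the algebra $L=\prod_i\F_{q^{d_i}}$. Let $T_\lambda\le G$ be the group of multiplications by elements of $L$ of norm $1$.

Suppose that $g\in G$ has distinct eigenvalues and that the irreducible factors of its characteristic polynomial have degrees $d_1,\dots,d_l$. Then $g$ is conjugate in $\GL_d(\F_q)$ to an element of $T_\lambda$. The norm $L^\times\to\F_q^\times$ is surjective, so the conjugating element can be chosen in $G$.

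The elements with a repeated eigenvalue have density $O_d(1/q)$. Indeed, all their scalar multiples are zeros of the discriminant, and this nonzero polynomial has $O_d(q^{d^2-1})$ zeros among all matrices. It remains to decide which $T_\lambda$ are admissible.

\medskip
\underline{Case 1}: $l\ge2$.

Write $L=V_1\oplus V_2$, where $V_1$ is the first factor. Take $K$ split over $\F_q$, and identify $C$ with $\F_q^\times$ through the first coordinate. Let $\iota(t)\in T_\lambda$ act as $t^{d-d_1}$ on $V_1$ and as $t^{-d_1}$ on $V_2$.

Choose bases of $V_1$ and $V_2$. Let $N\cong\SL_2(\F_q)$ act on the span of one basis vector from each, fixing the other basis vectors. Conjugation by $\iota(t)$ multiplies the two off-diagonal entries by $t^d$ and $t^{-d}$. So \eqref{relation} holds with $e=d$.

\medskip
\underline{Case 2}: $l=1$ and $d$ is even.

Take $q'=q^{d/2}$ and $K=L=\F_{q^d}$. The maps $z\mapsto az+b\bar z$ embed $N\cong\SL_2(\F_{q'})$ in $G$. Put $\iota(t)=\pi(t,0)\in T_\lambda$. By \eqref{square}, the relation \eqref{relation} holds with $e=2$.

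\medskip
Summing Proposition \ref{admissible} over $\lambda$ proves Theorem \ref{even} for $\SL_d(\F_q)$.

For odd $d$, Case 1 covers every element of $\Omega$ with distinct eigenvalues. If $g\notin\Omega$, then the $d$ roots of its characteristic polynomial give $d$ distinct elements of $T_{(d)}$ conjugate to $g$. So $g=y^{-1}ty$ for at least $d|T_{(d)}|$ pairs $(t,y)$, and $|G\setminus\Omega|\le|G|/d$. This proves Theorem \ref{odd}. \qed

\subsection{Symplectic groups}

Let $G=\Symp_d(\F_q)$. We use the standard description of its maximal tori; see \cite{Car}. They form $O_d(1)$ conjugacy classes, and their union has density $1-O_d(1/q)$. Each is a product of maximal tori of the factors of a subgroup
\[
\prod_i\SL_2(\F_{q^{m_i}})\le G,\qquad\sum_im_i=d/2.
\]
By \eqref{square}, applied in the first factor, every maximal torus is admissible with $e=2$. Proposition \ref{admissible} completes the proof of Theorem \ref{even}. \qed

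\subsection{Proof of Corollary \ref{khintchine}}

Choose $c\le1/3$ so that Theorems \ref{even} and \ref{odd} hold with exponent $3c$. Part (i) follows by taking every $f_j$ to be the indicator function of $E$ and using Markov's inequality.

Each $T_\lambda$ has at least $q-1$ elements, of which $O_{k,d}(1)$ have order less than $k$. By \eqref{weyl}, the elements of $G$ of order less than $k$ have density $O_{k,d}(1/q)$. For large $q$, the set in (i) therefore contains an element of order at least $k$. This gives (ii). \qed

\section{Proof of Theorem \ref{alt}}\label{permutations}

We work in $G=\Sym(n)$ and extend the functions $f_j$ by zero. One of them, say $f_i$, has mean zero on $\Alt(n)$, so it is orthogonal to the trivial and sign characters. We must show that $\E_{g\in\Alt(n)}I(g)\to0$.

We use Corollary \ref{transfer} twice. The first application replaces the $f_j$ by functions that are insensitive to small changes of their argument. This allows us to modify $g$ so that almost all points lie in cycles of one convenient length, and the second application then finishes the proof.

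\subsection{Characters and cycles}

The \emph{level} of the character $\chi$ indexed by a partition $\lambda$ is $n-\max(\lambda_1,\lambda_1')$, where $\lambda'$ is the conjugate partition. We use three facts.

\begin{enumerate}[(C1)]
\item There is an absolute constant $b>0$ such that, for fixed $L,\delta>0$ and large $n$, if $\chi$ has level greater than $L$ and $\sigma$ moves at least $\delta n$ points, then $|\chi(\sigma)|\le e^{-b\delta L}\chi(1)$. This follows from Roichman's bound \cite{R}
\[
|\chi(\sigma)|\le\max(\lambda_1/n,\lambda_1'/n,\vartheta)^{b\,|\operatorname{supp}\sigma|}\chi(1),
\]
where $\vartheta<1$ is an absolute constant.

\item If $\chi$ has level at most $L$, and $\sigma$ is even and moves at most $\delta n$ points, then $\chi(\sigma)/\chi(1)\ge1-2L\delta$. Indeed, up to a twist by the sign, $\chi$ occurs in the permutation representation on $\{1,\dots,n\}^L$. There the average of the conjugates of $\sigma$ is a symmetric stochastic matrix with diagonal entries at least $1-L\delta$. Its eigenvalues are therefore at least $1-2L\delta$.

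\item If $\sigma$ has $n^{o(1)}$ fixed points, then $|\chi(\sigma)|\le\chi(1)^{1/2+o(1)}$ uniformly in $\chi$, by a theorem of Larsen and Shalev \cite{LS}. In particular, $\chi(\sigma)/\chi(1)\to0$ uniformly over $\chi$ other than the trivial and sign characters.
\end{enumerate}

\begin{lem}\label{cycles}
For every $\eta>0$ there is a positive integer $m=m(k,\eta)$ with the following property. Suppose that $g\in\Sym(n)$ has a nonempty collection of cycles, of total length $\ell$, whose lengths are all divisible by $m$. Then for all bounded $f_0,\dots,f_{k-1}$ and every $j$,
\[
I(g)\le\eta+O_k\Big(\max_{|\operatorname{supp}\sigma|=\ell}|\langle M_\sigma f_j,f_j\rangle|^c\Big).
\]
\end{lem}

\begin{proof}
Let $q$ be a large prime, take $K$ split, and put $m=(q-1)|N|$. Note that $(q-1)^2$ divides $m$.

Let $z$ act as $g^{r/(q-1)}$ on each chosen cycle, where $r$ is the length of that cycle, and trivially elsewhere. The group $A=\langle z\rangle$ has order $q-1$, commutes with $g$, and acts freely on the $\ell$ chosen points. Every prime dividing $r$ divides $r/(q-1)$, so $1+ur/(q-1)$ is coprime to $r$ for every integer $u$. Hence $ga$ is conjugate to $g$ for all $a\in A$. Lemma \ref{vonneumann} now gives $I(g)\le[f_j]_{k,A^{(R)}}$.

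Since $|N|$ divides $\ell$, there is a free action $\pi$ of $N$ on the chosen points. Any two free actions of a cyclic group on a finite set are conjugate, so we may arrange that $\iota(t)=\pi(t,0)$ has image $A$. Every $\pi(v)$ with $v\ne1$ moves exactly $\ell$ points. Apply Corollary \ref{transfer} to $t\mapsto\iota(t)^R$, with $e=2R$, and take $q$ large in terms of $k$ and $\eta$.
\end{proof}

\begin{lem}\label{longcycle}
Given $m$ and $\eta>0$, there is $\delta>0$ such that, for large $n$, all but a proportion $\eta$ of $\Alt(n)$ has a cycle whose length is divisible by $m$ and is at least $\delta n$.
\end{lem}

\begin{proof}
Let $J$ be the set of multiples of $m$ in $[\delta n,n/2]$, and let $Z$ count the cycles with length in $J$ of a random element of $\Sym(n)$. Put $\mu=\sum_{r\in J}1/r$. Then $\E Z=\mu$ and $\E Z(Z-1)=\mu^2$. By Chebyshev's inequality, $Z=0$ with probability at most $1/\mu$ in $\Sym(n)$, and so at most $2/\mu$ in $\Alt(n)$. Finally, $\mu\to m^{-1}\log(1/(2\delta))$ as $n\to\infty$.
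\end{proof}

\subsection{Completion of the proof}

Fix $\eta>0$, and take $m$ and $\delta$ from Lemmas \ref{cycles} and \ref{longcycle}. All parameters below depend only on $k$ and $\eta$, and $n$ is large.

\medskip
\underline{Step 1}: Smoothing the functions.

Choose $L$ large and then $\delta'>0$ small. Let $\tau$ be an even permutation moving between $\delta'n/2$ and $\delta'n$ points. Put
\[
f_j'=M_\tau f_j,\qquad u_j=(f_j-f_j')/2.
\]
These functions are bounded. By (C2), the part of $u_j$ of level at most $L$ has norm at most $L\delta'$. By (C1), every $\sigma$ moving at least $\delta n$ points therefore satisfies
\[
|\langle M_\sigma u_j,u_j\rangle|\le(L\delta')^2+e^{-b\delta L}.
\]
Let $I'$ be defined like $I$, using the functions $f_j'$. Replace the functions one at a time, applying Lemmas \ref{cycles} and \ref{longcycle} to each term containing some $u_j$. For suitable $L$ and $\delta'$, this gives
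\begin{equation}\label{smoothed}
\E_{g\in\Alt(n)}I(g)\le\E_{g\in\Alt(n)}I'(g)+O_k(\eta).
\end{equation}

If $\sigma$ is even and moves at most $\kappa n$ points, then (C1) and (C2) give, for each fixed $L'$,
\[
\E_{x,y}|f_j'(xy^{-1}\sigma y)-f_j'(x)|^2=2\langle f_j'-M_\sigma f_j',f_j'\rangle\le4L'\kappa+4e^{-b\delta'L'}.
\]
Choose $L'$ and then $\kappa>0$ so that this is at most $\eta^2$.

\medskip
\underline{Step 2}: Modifying the permutation.

Let $m'$ be a multiple of $m$ with $2k/m'\le\kappa$. The mean number of cycles in $\Alt(n)$ is $O(\log n)$, so all but a proportion $o(1)$ of the elements have at most $\log^2n$ cycles. Fix such an element $g$.

Cut each cycle of $g$ into consecutive blocks of length $m'$, leaving over fewer than $m'$ points. If the total number of blocks is odd, discard one. Let $g'$ permute each block cyclically, in the order inherited from $g$, and fix all other points. Then $g'$ is even and differs from $g$ at no more than $2n/m'$ points.

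For $j<k$, the even permutation $g^{-j}g'^j$ moves at most $\kappa n$ points. By the last estimate of Step 1,
\[
I'(g)\le I'(g')+k\eta.
\]
Apply Lemma \ref{cycles} to all the nontrivial cycles of $g'$. Their total length is $n-O(\log^2n)$. The function $f_i'$ is still orthogonal to the trivial and sign characters, so (C3) gives $I'(g')\le\eta+o(1)$.

Together with \eqref{smoothed}, this shows that $\E_{g\in\Alt(n)}I(g)\le O_k(\eta)+o(1)$, uniformly in the functions. Since $\eta$ was arbitrary, Theorem \ref{alt} follows. \qed

\end{document}
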